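\documentclass[12pt, a4paper]{article}

\usepackage{amsmath, amssymb, amsthm, amsfonts, natbib}

\title{Categoricity in Two Successive Cardinals\\ Without Larger Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\id}{id}
\newcommand{\K}{\mathcal K}
\newcommand{\Lang}{\mathcal L}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\F}{\mathbb F}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
Grossberg asked whether an abstract elementary class that is categorical in
$\lambda$ and $\lambda^+$, where $\lambda$ is at least its L\"owenheim--Skolem
number, must have a model of cardinality $\lambda^{++}$. Shelah proved that it
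must when $\lambda = \aleph_0$ and the class is analytic, and that under a weak
form of GCH categoricity in three successive cardinals gives a model in the
fourth. We answer the question negatively, in ZFC and for every infinite
$\lambda$. The classes we construct have amalgamation and joint embedding. For
$\lambda = \aleph_0$ the class is coanalytic.
\end{abstract}

\section{Introduction}

In the absence of compactness, the existence of large models has to be derived
from other hypotheses. \cite{sh88} showed that categoricity can serve this
purpose. An abstract elementary class that is categorical in $\aleph_0$ and
$\aleph_1$ has a model of cardinality $\aleph_2$, provided that it satisfies a
definability condition called $\PC_{\aleph_0}$. Grossberg asked whether the same
holds at every cardinal and without definability (see the introduction to
\citealp{sh576}):
\begin{quote}
If an abstract elementary class $\K$ is categorical in $\lambda$ and
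$\lambda^+$, where $\lambda \ge \LS(\K)$, does it have a model of cardinality
$\lambda^{++}$?
\end{quote}

This has been a test question for the local theory of abstract elementary
classes. \cite{sh576, shbook} proved the version with three successive
cardinals, under assumptions on cardinal arithmetic, and the theory of good
frames grew out of that work. More recently \cite{my} and \cite{mvy} obtained
models in $\lambda^{++}$ from amalgamation and stability in $\lambda$, together
with locality or continuity hypotheses. The proof of the eventual categoricity
conjecture announced in \cite{openai} concerns cardinals far above $\LS(\K)$,
where the existence of larger models is automatic. To our knowledge the question
itself has remained open, even for $\lambda = \aleph_0$ and under GCH.

We show that the answer is negative for every infinite $\lambda$. No set
theoretic hypothesis is needed. Our class has amalgamation and joint embedding,
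but it is not stable in $\lambda$. It is $\PC_\lambda$ whenever $\cf(\lambda) >
\omega$, so the theorem of \cite{sh88} does not generalise to those cardinals.
For $\lambda = \aleph_0$ it is coanalytic, whereas that theorem covers the
analytic classes.

The construction has parallels with two devices that \cite{haykazyan} used to prove
categoricity of quasiminimal classes without excellence. One is to work with
infinitary formulas that have infinitely many parameters. The other is to fix an
infinite reserve and give each finite set of elements its own tail of it. We
attach a structure to every well-order. By giving each pair of points its own
tail, we show that all well-orders of cardinality $\lambda$ yield the same
structure. Nevertheless one formula, with $\lambda$ parameters from a submodel,
defines the order outside that submodel. So the order is invisible in a single
model of cardinality $\lambda$, but it still bounds the length of chains. The
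coding by parity conditions is a variant of that of \cite{hs}, as analysed by
\cite{bk}. Tails in $[\lambda]^{<\omega}$ are also used in the generalisation of
that example by \cite{sv}. Our proofs do not depend on the results of these
papers.

Section \ref{background} recalls the definitions and the two theorems of Shelah.
In Section \ref{properties} we attach a structure to each linear order and
determine how much of the order it retains. Section \ref{main} contains the
counterexample and its further properties. We end with the cases that it leaves
open.

\section{Background}
\label{background}

We follow the conventions of \cite{baldwin}. The logic $\Lang_{\lambda^+,
\omega}$ allows conjunctions and disjunctions of at most $\lambda$ formulas. As
in \cite{haykazyan}, a formula may have infinitely many parameters.

\begin{definition}
An {\em abstract elementary class} is a class $\K$ of structures in a finitary
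language $\Lang$, with a partial order $\preceq$ that refines the substructure
relation and satisfies the following conditions.
\begin{itemize}
\item {\em Invariance}\newline
    Both $\K$ and $\preceq$ are preserved by isomorphisms.
\item {\em Coherence}\newline
    If $M_0 \preceq N$, $M_1 \preceq N$ and $M_0 \subseteq M_1$, then $M_0
    \preceq M_1$.
\item {\em Chains}\newline
    Let $\langle M_i : i < \rho \rangle$ be a continuous $\preceq$-increasing
    chain with union $M$. Then $M \in \K$ and $M_i \preceq M$ for all $i$. If
    moreover $M_i \preceq N$ for all $i$, then $M \preceq N$.
\item {\em L\"owenheim--Skolem property}\newline
    There is a cardinal $\mu \ge |\Lang| + \aleph_0$ such that every subset $X$
    of any $N \in \K$ is contained in some $M \preceq N$ with $|M| \le |X| +
    \mu$. The least such $\mu$ is denoted $\LS(\K)$.
\end{itemize}
\end{definition}

The class is {\em categorical} in $\lambda$ if it has exactly one model of
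cardinality $\lambda$ up to isomorphism. An embedding $h : M \to N$ is {\em
strong} if $h(M) \preceq N$. The class has {\em joint embedding} if any two
models embed strongly into a third. It has {\em amalgamation} if, whenever $M
\preceq N_1$ and $M \preceq N_2$, there are strong embeddings $h_1, h_2$ of
$N_1, N_2$ into a common model that agree on $M$.

In a class with amalgamation, elements $a_1 \in N_1$ and $a_2 \in N_2$ have the
same {\em Galois type} over $M$ if $h_1, h_2$ can be chosen with $h_1(a_1) =
h_2(a_2)$. The class is {\em stable} in $\lambda$ if there are at most $\lambda$
Galois types over each model of cardinality $\lambda$.

A class of structures is $\PC_\lambda$ if it consists of the reducts of the
models of an $\Lang'_{\lambda^+, \omega}$-sentence, for some larger language
$\Lang'$. An abstract elementary class is $\PC_\lambda$ if this holds both of
$\K$ and of the class of pairs $\langle N, M \rangle$ with $M \preceq N$, where
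$M$ is named by a predicate. When $\LS(\K) = \aleph_0$, being $\PC_{\aleph_0}$
amounts to the countable members of these two classes forming analytic sets; see
\cite{bl}.

We quote two results for comparison only. The first is from \cite{sh88}. The
second is from \cite{sh576}, in the form given in Chapter VI of \cite{shbook}.

\begin{theorem}
\label{shelah}
Let $\K$ be an abstract elementary class with $\LS(\K) \le \lambda$ that is
categorical in $\lambda$ and $\lambda^+$.
\begin{enumerate}
\item If $\lambda = \aleph_0$ and $\K$ is $\PC_{\aleph_0}$, then $\K$ has a
    model of cardinality $\aleph_2$.
\item If $2^\lambda < 2^{\lambda^+} < 2^{\lambda^{++}}$ and $\K$ is also
    categorical in $\lambda^{++}$, then $\K$ has a model of cardinality
    $\lambda^{+++}$.
\end{enumerate}
\end{theorem}

It is well known that categoricity in $\lambda^+$ alone gives no larger model.
The standard example is the starting point of our construction.

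\begin{example}
\label{wellorders}
Take the well-orders whose order type $\alpha$ satisfies $\lambda \le \alpha \le
\lambda^+$, and let $A \preceq B$ mean that $A$ is an initial segment of $B$.
This is an abstract elementary class with L\"owenheim--Skolem number $\lambda$.
It is categorical in $\lambda^+$ and has no larger model. However, it has
$\lambda^+$ non-isomorphic models of cardinality $\lambda$.
\end{example}

\section{Properties of Structures Attached to Linear Orders}
\label{properties}

Fix an infinite cardinal $\lambda$. Let $J$ be the set of finite subsets of
$\lambda$, and fix a well-ordering $\lhd$ of $J$ of type $\lambda$. The {\em
tail} of $s \in J$ is the set $\{j \in J : j \supseteq s\}$. Any two tails
intersect.

Let $\F_2$ be the field with two elements. Let $V$ be the set of functions $f :
J \to \F_2$ for which there is $s \in J$ such that $f(j)$ depends only on $j
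\cap s$. This is a vector space of cardinality $\lambda$. Every $f \in V$ is
constant on some tail, and we write $\lim f$ for its value there. The map $\lim
: V \to \F_2$ is linear and surjective.

For a linear order $A$ and $p = \langle x, y \rangle \in A^2$, put $c_A(p) = 1$
if $x < y$ and $c_A(p) = 0$ otherwise. We identify a set of pairs with its
characteristic function. Thus the sum of two such sets is their symmetric
difference.

\begin{definition}
Let $A$ be a linear order. The universe of the structure $M(A)$ is the disjoint
union of the following four sets, each named by a unary predicate:
\begin{itemize}
\item the set $J$;
\item the set $A$, whose elements we call {\em points};
\item $T = \{\langle p, f \rangle : p \in A^2,\ f \in V,\ \lim f = c_A(p)\}$;
\item $U = \{\langle j, g \rangle : j \in J,\ g \text{ a finite subset of }
    A^2\}$.
\end{itemize}
We write $T_p$ for the set of elements of $T$ with first coordinate $p$, and
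$U_j$ for the set of elements of $U$ with first coordinate $j$. These sets are
called {\em fibres}. The remaining relations of $M(A)$ are the order $\lhd$ on
$J$, the ternary relation $t \in T_{\langle x, y \rangle}$, the binary relation
$u \in U_j$, and the relation $R \subseteq T \times U$ given by
$$R(\langle p, f \rangle, \langle j, g \rangle) \iff f(j) + g(p) = 1.$$
We denote this finite relational language by $\Lang$.
\end{definition}

The order of $A$ is not among the relations of $M(A)$. All fibres are nonempty,
and $|M(A)| = \lambda + |A|$. If $A$ is a suborder of $B$, then $M(A)$ is a
substructure of $M(B)$. Each element involves only finitely many points, so for
every chain of linear orders
\begin{equation}
\label{union}
M\Big(\bigcup_i A_i\Big) = \bigcup_i M(A_i).
\end{equation}

We begin by describing the isomorphisms between these structures. Let $\pi : A
\to B$ be an injection, not necessarily order preserving. We let it act on pairs
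and on sets of pairs. Let $e = \langle e_j : j \in J \rangle$ be a family of
finite subsets of $B^2$, and for $q \in B^2$ define $e^q : J \to \F_2$ by
$e^q(j) = e_j(q)$. Call $\langle \pi, e \rangle$ {\em admissible} if
$$e^{\pi p} \in V \quad \text{and} \quad \lim e^{\pi p} = c_A(p) + c_B(\pi p)
\qquad \text{for all } p \in A^2.$$
In that case let $\theta_{\pi, e} : M(A) \to M(B)$ be the map that fixes $J$
pointwise, agrees with $\pi$ on points, and is given on $T$ and $U$ by
$$\langle p, f \rangle \mapsto \langle \pi p, f + e^{\pi p} \rangle, \qquad
\langle j, g \rangle \mapsto \langle j, \pi g + e_j \rangle.$$

\begin{proposition}
\label{maps}
Let $A$ and $B$ be linear orders.
\begin{enumerate}
\item If $\langle \pi, e \rangle$ is admissible, then $\theta_{\pi, e}$ is an
    embedding. It is an isomorphism if $\pi$ is a bijection.
\item Let $\theta : M(A) \to M(B)$ be an embedding that fixes $J$ pointwise, and
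    let $\pi$ be its restriction to $A$. Assume that for all $j \in J$ and $q
    \in B^2 \setminus \pi(A)^2$, the elements of $\theta(U_j)$ all have the same
    $R$-neighbours in $T_q$. Then $\theta = \theta_{\pi, e}$ for an admissible
    pair $\langle \pi, e \rangle$.
\item Every isomorphism $M(A) \to M(B)$ is of the form $\theta_{\pi, e}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By admissibility $\theta_{\pi, e}$ maps $T_p$ bijectively onto $T_{\pi p}$.
It maps $U_j$ injectively into $U_j$, and onto it if $\pi$ is a bijection. It
preserves $R$ and its negation because
$$(f + e^{\pi p})(j) + (\pi g + e_j)(\pi p) = f(j) + e_j(\pi p) + g(p) +
e_j(\pi p) = f(j) + g(p).$$

(2) Define $e_j$ by $\theta \langle j, \emptyset \rangle = \langle j, e_j
\rangle$. Since $\theta$ respects fibres, we may write $\theta \langle p, f
\rangle = \langle \pi p, f' \rangle$ and $\theta \langle j, g \rangle = \langle
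j, g' \rangle$. Since $\theta$ preserves $R$ and its negation,
$$f'(j) + g'(\pi p) = f(j) + g(p).$$
Taking $g = \emptyset$ and letting $j$ vary, we get $f' = f + e^{\pi p}$. So
$e^{\pi p} = f + f'$ lies in $V$ and has limit $c_A(p) + c_B(\pi p)$. Thus
$\langle \pi, e \rangle$ is admissible. Substituting back gives $g'(\pi p) =
g(p) + e_j(\pi p)$ for all $p \in A^2$. For $q \notin \pi(A)^2$ the assumption
gives $g'(q) = e_j(q)$. Hence $g' = \pi g + e_j$.

(3) An isomorphism fixes $J$ pointwise, because well-orders are rigid. The
assumption of (2) is vacuous when $\pi$ is onto.
\end{proof}

It follows that $M(A)$ retains nothing of the order when $A$ is small. We correct
each pair on its own tail, so that every $j \in J$ is involved in only finitely
many corrections.

\begin{corollary}
\label{forget}
Let $A$ and $B$ be linear orders of cardinality $\lambda$. Then every bijection
$\pi : A \to B$ extends to an isomorphism $M(A) \to M(B)$.
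\end{corollary}

\begin{proof}
Choose an injection $\nu : B^2 \to \lambda$ and put
$$e_j = \{q \in B^2 : \nu(q) \in j \text{ and } c_A(\pi^{-1} q) \neq c_B(q)\}.$$
This set has at most $|j|$ elements, so it is finite. If $c_A(\pi^{-1} q) =
c_B(q)$, then $e^q = 0$. Otherwise $e^q$ is the characteristic function of the
tail of $\{\nu(q)\}$, which lies in $V$ and has limit $1$. So $\langle \pi, e
\rangle$ is admissible, and Proposition \ref{maps} applies.
\end{proof}

The order can be recovered once we have parameters from a substructure. For
$\bar u = \langle u_j : j \in J \rangle$ consider the $\Lang_{\lambda^+,
\omega}$-formula
$$\phi(x, y; \bar u) = \exists t \Big(t \in T_{\langle x, y \rangle} \land
\bigvee_{s \in J} \bigwedge_{j \supseteq s} R(t, u_j)\Big).$$

\begin{proposition}
\label{recover}
Let $A$ be a suborder of $B$. For each $j \in J$ let $u_j$ be any element of the
fibre $U_j$ of $M(A)$. Then the following hold in $M(B)$.
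\begin{enumerate}
\item For $\langle x, y \rangle \in B^2 \setminus A^2$ we have $\phi(x, y; \bar
    u)$ if and only if $x < y$.
\item An element $u \in U_j$ belongs to $M(A)$ if and only if $u$ and $u_j$ have
    the same $R$-neighbours in $T_q$ for every $q \in B^2 \setminus A^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u_j = \langle j, g_j \rangle$ with $g_j \subseteq A^2$. Let $q \in B^2
\setminus A^2$ and $t = \langle q, f \rangle \in T_q$. As $g_j(q) = 0$, we have
$R(t, u_j)$ if and only if $f(j) = 1$. This holds on a tail if and only if
$c_B(q) = \lim f = 1$, which proves (1). An element $\langle j, g \rangle$ has
the same $R$-neighbours as $u_j$ in $T_q$ if and only if $g(q) = 0$, which
proves (2).
\end{proof}

\section{The Counterexample}
\label{main}

We now apply the construction to the well-orders of Example \ref{wellorders}.

\begin{definition}
Let $\K^\lambda$ be the class of $\Lang$-structures isomorphic to $M(\alpha)$ for
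some ordinal $\alpha$ with $\lambda \le \alpha \le \lambda^+$. For a substructure
$M$ of $N$, put $M \preceq N$ if there are ordinals $\lambda \le \alpha \le \beta
\le \lambda^+$ and an isomorphism $N \to M(\beta)$ that maps $M$ onto
$M(\alpha)$.
\end{definition}

By Corollary \ref{forget}, a model of cardinality $\lambda$ can be identified
with $M(\alpha)$ for many different $\alpha$. So it is not obvious even that
$\preceq$ is transitive. The next two propositions deal with this. The first
shows that any identification of a submodel can be continued.

\begin{proposition}
\label{extension}
Let $M \preceq N$ and let $\theta : M \to M(\gamma)$ be an isomorphism, where
$\lambda \le \gamma \le \lambda^+$. Then $\theta$ extends to an isomorphism $N
\to M(\delta)$ for some $\delta$ with $\gamma \le \delta \le \lambda^+$.
\end{proposition}

\begin{proof}
We may assume that $M = M(\alpha)$, $N = M(\beta)$ and $\alpha < \beta \le
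\lambda^+$. By Proposition \ref{maps} we have $\theta = \theta_{\pi, e}$, where
$\pi : \alpha \to \gamma$ is a bijection. In particular $\gamma < \lambda^+$.
Write $\beta = \alpha + \eta$ and put $\delta = \gamma + \eta$. Since $\gamma <
\lambda^+$ and $\eta \le \lambda^+$, we have $\delta \le \lambda^+$.

Extend $\pi$ to a bijection $\hat\pi : \beta \to \delta$ by $\hat\pi(\alpha +
\xi) = \gamma + \xi$. Let $p \in \beta^2 \setminus \alpha^2$. Then $c_\beta(p) =
c_\delta(\hat\pi p)$. Also $e^{\hat\pi p} = 0$, since every $e_j$ is contained in
$\gamma^2$. So $\langle \hat\pi, e \rangle$ is admissible, and $\theta_{\hat\pi,
e}$ is the required extension.
\end{proof}

The second shows that above a fixed submodel there are no submodels except the
expected ones. This is where we use the formula $\phi$.

\begin{proposition}
\label{interval}
Let $\lambda \le \alpha \le \beta \le \lambda^+$ and $M(\alpha) \subseteq M
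\preceq M(\beta)$. Then $M = M(\gamma)$ for some $\gamma$ with $\alpha \le \gamma
\le \beta$.
\end{proposition}

\begin{proof}
Let $C$ be the set of points of $M$, so that $\alpha \subseteq C \subseteq
\beta$. Put $u_j = \langle j, \emptyset \rangle$. These elements lie in
$M(\alpha)$ and hence in $M$. Choose an isomorphism $h : M(\beta) \to M(\beta')$
that maps $M$ onto some $M(\alpha')$. As $h$ fixes $J$ pointwise, $h(u_j)$ lies
in the fibre $U_j$ of $M(\alpha')$.

Let $x \in C$ and $y \in \beta \setminus C$. Then $h(x) < \alpha' \le h(y)$.
Proposition \ref{recover}(1), applied to $\alpha' \subseteq \beta'$, gives
$M(\beta') \models \phi(h(x), h(y); h(\bar u))$. Hence $M(\beta) \models \phi(x,
y; \bar u)$. Since $y \notin \alpha$, the same proposition applied to $\alpha
\subseteq \beta$ gives $x < y$. Therefore $C$ is an initial segment of $\beta$,
that is, an ordinal $\gamma$.

Both $M$ and $M(\gamma)$ contain $J$, and both meet $T$ in the union of the
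fibres $T_p$ with $p \in \gamma^2$. Now apply Proposition \ref{recover}(2) to
$\alpha' \subseteq \beta'$ and pull back along $h$. We find that $u \in U_j$ lies
in $M$ if and only if it has the same $R$-neighbours as $u_j$ in every $T_q$ with
$q \in \beta^2 \setminus \gamma^2$. By the same proposition applied to $\gamma
\subseteq \beta$, this holds if and only if $u \in M(\gamma)$. So $M =
M(\gamma)$.
\end{proof}

These two facts reduce the axioms to the corresponding statements about ordinals.

\begin{theorem}
\label{theorem}
Let $\lambda$ be an infinite cardinal. Then $\langle \K^\lambda, \preceq \rangle$
is an abstract elementary class in a finite relational language, with
L\"owenheim--Skolem number $\lambda$. It has amalgamation and joint embedding. It
is categorical in $\lambda$ and in $\lambda^+$, and has no model of cardinality
greater than $\lambda^+$.
\end{theorem}

\begin{proof}
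By definition, $\K^\lambda$ and $\preceq$ are invariant under isomorphisms, and
$\preceq$ is reflexive and refines the substructure relation. For transitivity
let $M_0 \preceq M_1 \preceq M_2$. Choose an isomorphism $M_1 \to M(\gamma)$ that
maps $M_0$ onto $M(\alpha)$, as in the definition of $\preceq$. Its extension to
$M_2$, given by Proposition \ref{extension}, shows that $M_0 \preceq M_2$.

For coherence let $M_0 \subseteq M_1$, with $M_0 \preceq N$ and $M_1 \preceq N$.
We may assume that $M_0 = M(\alpha)$ and $N = M(\beta)$. By Proposition
\ref{interval} we have $M_1 = M(\gamma)$ for some $\gamma \ge \alpha$. So $M_0
\preceq M_1$.

Let $\langle M_i : i < \rho \rangle$ be a continuous $\preceq$-increasing chain.
We may assume that $\rho$ is a limit ordinal, and we write $M_\rho$ for the
union. We construct an increasing sequence of isomorphisms $\theta_i : M_i \to
M(\alpha_i)$ for $i \le \rho$, with $\lambda \le \alpha_i \le \lambda^+$. Choose
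$\theta_0$ arbitrarily, and use Proposition \ref{extension} at successor stages.
At a limit $i$ put $\theta_i = \bigcup_{k < i} \theta_k$ and $\alpha_i = \sup_{k
< i} \alpha_k$. Then $\alpha_i \le \lambda^+$, and $\theta_i$ is an isomorphism
onto $M(\alpha_i)$ by (\ref{union}). The map $\theta_\rho$ shows that $M_\rho \in
\K^\lambda$ and that $M_i \preceq M_\rho$ for all $i < \rho$.

Assume in addition that $M_i \preceq N$ for all $i < \rho$. We may suppose that
$N = M(\beta)$ and $M_0 = M(\gamma_0)$. By Proposition \ref{interval} each $M_i$
equals $M(\gamma_i)$ for some $\gamma_i \le \beta$. Hence $M_\rho = M(\sup_{i <
\rho} \gamma_i) \preceq N$.

Next let $X \subseteq M(\beta)$, where $\lambda \le \beta \le \lambda^+$. If
$|M(\beta)| \le |X| + \lambda$, then $M(\beta)$ itself witnesses the
L\"owenheim--Skolem property. Otherwise $\beta = \lambda^+$ and $|X| \le
\lambda$. By (\ref{union}) and the regularity of $\lambda^+$, we then have $X
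\subseteq M(\alpha)$ for some $\alpha$ with $\lambda \le \alpha < \lambda^+$.
There are no models of cardinality less than $\lambda$, so $\LS(\K^\lambda) =
\lambda$. This completes the verification of the axioms.

Every model embeds strongly into $M(\lambda^+)$, which gives joint embedding. For
amalgamation let $M \preceq N_1$ and $M \preceq N_2$. Fix an isomorphism $M \to
M(\gamma)$ with $\lambda \le \gamma \le \lambda^+$, and extend it to each of
$N_1$ and $N_2$ by Proposition \ref{extension}. The two extensions are strong
embeddings into $M(\lambda^+)$ that agree on $M$.

Finally, the structures $M(\alpha)$ with $\lambda \le \alpha < \lambda^+$ have
cardinality $\lambda$, and they are all isomorphic by Corollary \ref{forget}. Up
to isomorphism the only other model is $M(\lambda^+)$, which has cardinality
$\lambda^+$.
\end{proof}

The same class shows that categoricity in $\lambda$ and $\lambda^+$ does not
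imply stability in $\lambda$, even with amalgamation. In particular it does not
imply that the models of cardinality $\lambda$ carry a good $\lambda$-frame.

\begin{corollary}
In $\K^\lambda$ there are exactly $\lambda^+$ Galois types over the model of
cardinality $\lambda$.
\end{corollary}

\begin{proof}
Take the model to be $M(\lambda)$. By Proposition \ref{extension} each of its
strong extensions embeds strongly into $M(\lambda^+)$ over it. So there are at
most $\lambda^+$ types, and it is enough to consider amalgams inside
$M(\lambda^+)$.

Let $\lambda \le \beta \le \lambda^+$ and let $h : M(\beta) \to M(\lambda^+)$ be
a strong embedding that fixes $M(\lambda)$ pointwise. By Proposition
\ref{interval} it is an isomorphism onto some $M(\gamma)$. It fixes the
parameters $\langle j, \emptyset \rangle$, so by Proposition \ref{recover}(1) it
induces an order isomorphism from $\beta \setminus \lambda$ onto $\gamma
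\setminus \lambda$. Hence $h$ fixes every point. It follows that distinct points
of $M(\lambda^+)$ have distinct Galois types over $M(\lambda)$.
\end{proof}

It remains to compare $\K^\lambda$ with the definability hypothesis in Theorem
\ref{shelah}(1). At cardinals of uncountable cofinality the analogous hypothesis
holds. The reason is the known fact that the ordinal $\lambda^+$ can then be
pinned down in $\Lang_{\lambda^+, \omega}$ with extra predicates (see
\citealp{barwisekunen}). We include the argument.

\begin{proposition}
If $\cf(\lambda) > \omega$, then $\langle \K^\lambda, \preceq \rangle$ is
$\PC_\lambda$.
\end{proposition}

\begin{proof}
Add to $\Lang$ a binary relation $<$, a constant for each $j \in J$, and further
constants $u_j$ for $j \in J$. As $|V| = |J| = \lambda$, a sentence of
$\Lang_{\lambda^+, \omega}$ in this language can express the following.
\begin{itemize}
\item The four predicates partition the universe, and each relation holds only
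    between elements of the appropriate kinds. The constants for $J$ enumerate
    its predicate without repetition, in the order $\lhd$. The relation $<$
    linearly orders the points. The fibres partition $T$ and $U$, and $u_j \in
    U_j$.
\item For each pair $p$ of points, sending $t$ to the characteristic function of
    $\{j : R(t, u_j)\}$ is a bijection from $T_p$ onto $\{f \in V : \lim f =
    c(p)\}$. Here $c$ is the characteristic function of $<$.
\item For each $u \in U_j$ there is a finite set $g$ of pairs of points such
    that $R(t, u)$ and $R(t, u_j)$ differ exactly when $t \in \bigcup_{p \in g}
    T_p$. Each finite $g$ arises from exactly one $u \in U_j$.
\end{itemize}
The models of this sentence are the copies of the structures $M(A)$, expanded by
the order of $A$, the names for $J$ and $u_j = \langle j, \emptyset \rangle$.

Add binary relations $E_i$ on the points, for $i < \cf(\lambda)$. Require that,
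for each point $x$, the sets $\{y : E_i(x, y)\}$ increase with $i$, have union
$\{y : y < x\}$, and are each isomorphic to an ordinal less than $\lambda$.
Require also that $A$ is not isomorphic to an ordinal less than $\lambda$. These
requirements can be expressed, since each such ordinal is characterised by an
$\Lang_{\lambda^+, \omega}$-sentence.

As $\cf(\lambda) > \omega$, an infinite descending sequence below $x$ would lie
in one of the sets $\{y : E_i(x, y)\}$. So $A$ is well-ordered. Each point has at
most $\lambda$ predecessors, so the order type of $A$ is at least $\lambda$ and
at most $\lambda^+$. Conversely every such well-order admits relations $E_i$ as
required, because a set of cardinality at most $\lambda$ is an increasing union
of $\cf(\lambda)$ sets of cardinality less than $\lambda$. Hence $\K^\lambda$ is
$\PC_\lambda$.

For the class of pairs, add a predicate for an initial segment $A_0$ of $A$ that
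is not isomorphic to an ordinal less than $\lambda$. Then say that the
distinguished substructure consists of $J$, the set $A_0$, the fibres $T_p$ with
$p \in A_0^2$, and those $u \in U$ whose set $g$ is contained in $A_0^2$.
\end{proof}

For $\lambda = \aleph_0$ the class cannot be $\PC_{\aleph_0}$, by Theorems
\ref{shelah} and \ref{theorem}. Its countable models form a single isomorphism
class, which is Borel by Scott's theorem. So the failure lies in the relation
$\preceq$, and the next proof shows that it comes from a single well-foundedness
condition.

\begin{proposition}
Let $\lambda = \aleph_0$. The set of pairs $\langle N, M \rangle$ such that $N$
has universe $\omega$ and $M \preceq N$ is coanalytic.
\end{proposition}

\begin{proof}
We may restrict attention to the Borel set of pairs where $M$ is a substructure
of $N$ and both are isomorphic to $M(\omega)$. We identify the predicate $J$ of
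$N$ with $J$ by means of $\lhd$. Let $C \subseteq D$ be the sets of points of $M$
and $N$. We show that $M \preceq N$ if and only if the following conditions hold.
\begin{enumerate}
\item $M$ contains $J$.
\item For $q \in D^2 \setminus C^2$, $t \in T_q$ and $j \in J$, the truth value
    $r_t(j)$ of $R(t, u)$ is the same for all $u \in U_j \cap M$. Moreover $r_t
    \in V$.
\item There is a well-ordering of $D \setminus C$ with the following property.
    For $\langle x, y \rangle \in D^2 \setminus C^2$ and $t \in T_{\langle x, y
    \rangle}$, we have $\lim r_t = 1$ if and only if either $x \in C$, or $x, y
    \notin C$ and $x$ precedes $y$.
\end{enumerate}
The first two conditions are Borel, as $V$ is countable. In the third, the only
candidate for the ordering is read off from the limits in a Borel way. So that
condition is coanalytic.

The conditions are necessary, by the computation in the proof of Proposition
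\ref{recover}. Conversely assume that they hold. Identify $N$ with $M(D)$ for
some ordering of $D$, and choose an isomorphism $\theta : M(\omega) \to M$. By
conditions (1) and (2) and Proposition \ref{maps}(2), we have $\theta =
\theta_{\pi, e}$ as a map into $M(D)$.

Let $D'$ be the set $D$ with a new order. First comes $C$, ordered so that $\pi$
is increasing, and then $D \setminus C$, ordered as in condition (3). For $q \in
C^2$ admissibility of $\langle \pi, e \rangle$ gives $e^q \in V$ and $\lim e^q =
c_{D'}(q) + c_D(q)$. For $q \notin C^2$ pick $t = \langle q, f \rangle \in T_q$.
Since $\langle j, e_j \rangle \in M$ for all $j$, we have $r_t = f + e^q$. So
again $e^q \in V$ and $\lim e^q = c_{D'}(q) + c_D(q)$.

Therefore $\theta_{\id, e}$ is an isomorphism from $M(D')$ onto $N$, and it maps
$M(C)$ onto $M$. As $C$ is an infinite initial segment of the countable
well-order $D'$, we conclude that $M \preceq N$.
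\end{proof}

\section{Concluding Remarks}

Under GCH, Theorems \ref{shelah}(2) and \ref{theorem} determine how much
categoricity produces a larger model in an arbitrary abstract elementary class.
Three successive cardinals always suffice, and at no cardinal do two suffice. We
do not know whether the cardinal arithmetic can be removed from the result for
three cardinals.

Our classes have L\"owenheim--Skolem number exactly $\lambda$, and we have
described them only by reducts. Two restricted forms of Grossberg's question are
therefore not decided here. One assumes that $\LS(\K) < \lambda$. The other
assumes that $\lambda$ is uncountable and that $\K$ consists of all the models of
a sentence of $\Lang_{\lambda^+, \omega}$.

\end{document}
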